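# EPPA for homogeneous coloured graphs (A theorem without classification)

Claude

*Autonomous unpublished manuscript*

**Abstract.** A class of finite structures has the extension property for partial automorphisms (EPPA) if every member $A$ lies in a member $B$ whose automorphisms extend all isomorphisms between substructures of $A$. For graphs, metric spaces and their relatives, EPPA has so far been derived from a description of the class and an explicit rule for filling in missing edges.

We show that neither is needed. Let $\mathcal K$ be any strong amalgamation class of complete graphs whose edges have finitely many colours. Suppose that, in its Fraïssé limit, stabilisers of finite sets are primitive on their orbits. We prove that $\mathcal K$ has EPPA and that the automorphism group of the limit has ample generics. The main step is a completion theorem: a coloured graph whose cliques lie in $\mathcal K$, and whose short cycles have chords, can be completed in $\mathcal K$ without losing any automorphism. The completion is found using the Borsuk–Ulam theorem.

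## 1. Introduction

A *partial automorphism* of a finite structure $A$ is an isomorphism between two of its substructures. A finite structure $B\supseteq A$ is an *EPPA-witness* for $A$ if each of these maps is the restriction of an automorphism of $B$. A class has *EPPA*, or the *Hrushovski property*, if each of its members has an EPPA-witness in the class.

Hrushovski [Hru92] proved EPPA for graphs. His theorem gave the small index property of the random graph [HHLS93], and EPPA became the standard route to ample generics [KR07]. It was later proved for classes with forbidden homomorphisms [HL00], free amalgamation classes [HO03, SS19], metric spaces [Sol05, Ver08], generalised metric spaces [Con19, Kon19] and most of the known metrically homogeneous graphs [ABWH+17].

Hubička, Konečný and Nešetřil [HKN22] unified this work. By their Theorem 1.6, a strong amalgamation class of irreducible structures has EPPA if it is a *locally finite automorphism-preserving* subclass of a class with EPPA. Both conditions concern the completion of partial structures, and applications verify them by designing a completion algorithm for the class at hand. The concluding section of [HKN22] names the need for such a procedure as one of two main weaknesses of the known constructions.

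Designing an algorithm requires knowing the class. However, homogeneous edge-coloured complete graphs are classified for two colours [LW80] and not in general (see [HK25] for the classification programme). We prove EPPA for these structures directly from amalgamation and a primitivity assumption.

### 1.1. The main results

Let $L$ be a finite set of *colours*. An *$L$-graph* is a graph with each edge coloured by an element of $L$. Complete $L$-graphs are thus structures in a finite symmetric binary language. Metric spaces with distances in a finite set are examples.

A strong amalgamation class with Fraïssé limit $M$ is *hereditarily primitive* if, for every finite $C\subseteq M$, the pointwise stabiliser of $C$ acts primitively on each of its orbits in $M\setminus C$. This holds whenever $M$ has no algebraicity and has weak elimination of imaginaries (Section 6.3).

**Theorem 1.1.** *Let $L$ be finite. Every hereditarily primitive strong amalgamation class of finite complete $L$-graphs has EPPA.*

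The class may have infinitely many minimal forbidden substructures, of any shape. We assume no canonical amalgamation and no independence relation. Symmetry of the colours cannot be dropped: finite linear orders form a hereditarily primitive strong amalgamation class without EPPA.

A graph is *$N$-chordal* if it has no induced cycle whose length is between $4$ and $N$. A *completion* of an $L$-graph is a complete $L$-graph obtained from it by adding coloured edges. Theorem 1.1 rests on the following result.

**Theorem 1.2 (Automorphism-preserving completions).** *For every finite $L$ and every $\omega\geq1$ there is $N$ with the following property. Let $\mathcal K$ be as in Theorem 1.1, and let $\Gamma$ be a finite $N$-chordal $L$-graph whose cliques belong to $\mathcal K$ and have at most $\omega$ vertices. Then $\Gamma$ has a completion in $\mathcal K$ which is preserved by every automorphism of $\Gamma$.*

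The proof of Theorem 1.2 is self-contained apart from the Borsuk–Ulam theorem. To deduce Theorem 1.1 we use Otto's construction of $N$-chordal EPPA-witnesses (Theorem 2.2).

### 1.2. Applications of our results

**Corollary 1.3.** *Let $M$ be the Fraïssé limit of a class as in Theorem 1.1. Then $\mathrm{Aut}(M)$ is amenable and has ample generics. In particular, it has the small index property, and every homomorphism from it to a separable topological group is continuous.*

### 1.3. The method

We first build an operator which, relative to a fixed finite set, erases the colours of distant pairs and keeps those of close pairs. This operator has to be applied around every clique of $\Gamma$. Different applications need not commute, so the outcome depends on an order of the cliques and need not be invariant. We arrange that each pair of vertices is affected by at most two cliques. Partial applications are then parametrised by a sphere on which reversal of the order is the antipodal map, and the Borsuk–Ulam theorem finds a parameter where the order is irrelevant.

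The folding procedure of Section 4 is modelled on the dismantling of finite structures [LLT07, BBDL21]. Chains of implications between colours, as in Section 3, were used by Wrona [Wro20] in constraint satisfaction. Completing a locally tree-like witness is the strategy of [Sol05] and [HKN22].

Section 2 fixes notation. Section 3 bounds chains of implications, and is the only place where primitivity is used. Section 4 constructs the operators, and Section 5 proves Theorem 1.2. Section 6 derives Theorem 1.1 and Corollary 1.3.

## 2. Background and notation

Throughout, $\mathcal K$ is a class as in Theorem 1.1, $M$ is its Fraïssé limit, and $G=\mathrm{Aut}(M)$. We identify a structure with its vertex set. The colour of a pair $e=uv$ is denoted by $c(e)$ or $c(u,v)$. A finite complete $L$-graph is *valid* if it belongs to $\mathcal K$. The empty set counts as a valid clique.

For finite $C\subseteq M$, let $G_C$ be the pointwise stabiliser of $C$. For $a,b\in M\setminus C$ we write $a\equiv_C b$ if they have the same colours to $C$, that is, if they lie in one $G_C$-orbit. By strong amalgamation all these orbits are infinite.

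### 2.1. Swaps and twins

**Observation 2.1.**

1. *If $a\equiv_C b$, then some element of $G_C$ exchanges $a$ and $b$.*
2. *There is a colour $\tau$ such that, for every valid $Y$ and $u\in Y$, the graph $Y$ stays valid when we add a vertex $u'$ with $c(u,u')=\tau$ and $c(u',v)=c(u,v)$ for all other $v$.*

*Proof.* Since colours are symmetric, the transposition of $a$ and $b$ is an automorphism of $C\cup\{a,b\}$. This gives (1).

For (2), suppose that each colour $k$ fails for some $(Y_k,u)$. Amalgamate all $Y_k$ over $u$ to obtain $Y$. A strong amalgam of two copies of $Y$ over $Y\setminus\{u\}$ provides a colour which works for every $Y_k$, a contradiction. ∎

We fix such a $\tau$ and call $u'$ a *twin* of $u$. Repeating (2), we can replace any vertex by a $\tau$-coloured clique of twins.

### 2.2. Locally chordal witnesses

**Theorem 2.2 (Otto [Ott24]).** *Let $A$ be a finite complete $L$-graph and let $N\geq3$. There are a finite $L$-graph $\Gamma\supseteq A$ and a family of copies of $A$ in $\Gamma$ such that:*

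1. *every partial automorphism of $A$ extends to an automorphism of $\Gamma$;*
2. *$\Gamma$ is $N$-chordal;*
3. *every clique with at most $N$ vertices lies in one of the copies.*

This is the existence of finite, fully symmetric, $N$-acyclic realisations of amalgamation patterns [Ott24, Section 4.4]. It is applied, as in the treatment of EPPA in that paper, to the pattern with one site $A$ whose links are the partial automorphisms of $A$. Full symmetry gives (1), and $N$-acyclicity means (2) and (3). The groupoids behind the construction come from [Ott18]; see also [ABO25].

## 3. Chains of implications

Put $n_0=|L|^2\,2^{|L|}$. We first show that information about the colours of one vertex cannot be passed along a long chain.

**Lemma 3.1.** *Let $C\subseteq M$ be finite, let $y\equiv_C y'$, and let $a_0,\dots,a_n$ be distinct vertices outside $C\cup\{y,y'\}$. Let $S_0,\dots,S_n\subseteq L$ satisfy $c(y,a_i)\in S_i$ and $c(y',a_i)\notin S_i$ for all $i$. Suppose that*
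$$c(z,a_i)\in S_i\ \Longrightarrow\ c(z,a_{i-1})\in S_{i-1}$$
*for all $i\geq1$ and all $z\equiv_C y$ outside $\{a_{i-1},a_i\}$. Then $n<n_0$.*

*Proof.* Otherwise there are $i<j$ with the same triple $(c(y,a_i),c(y',a_i),S_i)$. Put $a=a_i$, $b=a_j$ and $S=S_i$. For all but finitely many $z\equiv_C y$, if $c(z,b)\in S$ then $c(z,a)\in S$.

By Observation 2.1, some $g\in G$ fixes $y$ and $y'$ and exchanges $a$ and $b$. Put $C^*=C\cup gC$. Then $y\equiv_{C^*}y'$, and therefore $a,b\notin C^*$. Define
$$X_p=\{z\neq p: z\equiv_{C^*}y,\ c(z,p)\in S\},$$
and write $p\approx q$ if $X_p$ and $X_q$ differ by a finite set. This is a $G_{C^*}$-invariant equivalence relation.

The implication above and its image under $g$ show that $a\approx b$. Choose $a'\neq a$ with $a'\equiv_{C^*\cup\{b\}}a$. Then $a'\approx b\approx a$. By primitivity, the whole $G_{C^*}$-orbit of $a$ lies in one class.

Now take $h\in G_{C^*}$ with $hy'=y$. Then $y\notin\{a,ha\}$ and $y\in X_a\setminus X_{ha}$. The infinite orbit of $y$ over $C^*\cup\{a,ha\}$ therefore lies in $X_a\setminus X_{ha}$. This contradicts $a\approx ha$. ∎

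Next we allow both ends of a pair to change along the chain. Let $Y$ be valid, let $C\subseteq Y$, and let $\mathcal E$ be a set of pairs in $Y\setminus C$. Suppose that each $e\in\mathcal E$ has an idempotent map $r_e\colon L\to L$ fixing $c(e)$, and that the following holds.

> **(R)** If $C\subseteq X\subseteq Y$ and a recolouring of the pairs from $\mathcal E$ in $X$ is valid, then it stays valid when the maps $r_e$ are applied to the colours of all these pairs.

A colour $k$ is *possible* for $e$ over a set $W$ disjoint from $e$ if $W\cup e$ is valid after recolouring $e$ with $k$. A set $W\subseteq Y\setminus(C\cup e)$ *pins* $e$ if $r_e$ sends every colour possible for $e$ over $C\cup W$ to $c(e)$.

Every pair in $\mathcal E$ has *depth at least $0$*. A pair $uw\in\mathcal E$ has *depth at least $i+1$* if it is pinned by a set $W$ such that, for each $z\in W$, one of $uz$, $wz$ belongs to $\mathcal E$ and has depth at least $i$.

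**Lemma 3.2.** *A pair of depth at least $2n_0$ is pinned by the empty set.*

*Proof.* Suppose that $e_0$ is a counterexample, and put $n=2n_0$. We construct sets $C=C_0\subseteq\dots\subseteq C_n\subseteq Y$, pairs $e_i=(u_i,w_i)$ disjoint from $C_i$ and of depth at least $n-i$, and sets $T_i\subseteq L$ such that:

- **(a)** $c(e_i)\in T_i$ and $r_{e_i}^{-1}(T_i)\subseteq T_i$;
- **(b)** some colour outside $T_i$ is possible for $e_i$ over $C_i$.

Start with $T_0=r_{e_0}^{-1}(c(e_0))$. Given stage $i<n$, let $W$ witness the depth of $e_i$. By (a), all colours possible for $e_i$ over $C_i\cup W$ lie in $T_i$. Add the vertices of $W$ to $C_i$ one at a time. By (b) we reach a set $C_{i+1}$ and a next vertex $z$ such that a colour outside $T_i$ is possible for $e_i$ over $C_{i+1}$, but none is possible over $C_{i+1}\cup\{z\}$.

Let $e_{i+1}$ be $(u_i,z)$ or $(z,w_i)$, chosen to have depth at least $n-i-1$. Define $T_{i+1}$ as follows.

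- **(c)** $k\in T_{i+1}$ if and only if every valid recolouring of the two pairs $e_i,e_{i+1}$ in $C_{i+1}\cup e_i\cup\{z\}$ which gives $e_{i+1}$ the colour $k$ gives $e_i$ a colour in $T_i$.

The choice of $z$ gives $c(e_{i+1})\in T_{i+1}$. If $k\notin T_{i+1}$, take a recolouring witnessing this and apply (R). By (a) for $T_i$, the result witnesses $r_{e_{i+1}}(k)\notin T_{i+1}$. So (a) holds at stage $i+1$.

For (b), say that $e_{i+1}=(u_i,z)$. Give $e_i$ a colour outside $T_i$ which is possible over $C_{i+1}$. Strongly amalgamate the resulting graph with $C_{i+1}\cup\{w_i,z\}$ over $C_{i+1}\cup\{w_i\}$. The pair $e_{i+1}$ receives a colour outside $T_{i+1}$. This finishes the construction.

By symmetry we may assume that $w_i\neq w_{i+1}$ for at least $n_0$ indices $i$. Regard $Y$ as a subset of $M$ and put $C^*=C_n$. A *$u$-chain* is a sequence $u'_0,\dots,u'_n$ in $M\setminus C^*$ such that, for each $i<n$, fixing $C_{i+1}$ and sending $u_i\mapsto u'_i$, $u_{i+1}\mapsto u'_{i+1}$ defines an isomorphism. Define *$w$-chains* likewise. For a $u$-chain and a $w$-chain with no common vertex, (c) gives
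$$c(u'_{i+1},w'_{i+1})\in T_{i+1}\ \Longrightarrow\ c(u'_i,w'_i)\in T_i.\tag{1}$$

By (b), choose $u'_n\equiv_{C^*}u_n$ with $c(u'_n,w_n)\notin T_n$, and put $w'_n=w_n$. Using (c) and the extension property of $M$, continue downwards to obtain chains with $c(u'_i,w'_i)\notin T_i$ for all $i$. Each step adds one vertex, which we choose outside $Y$ and different from all earlier ones.

Put $y=u_n$ and $y'=u'_n$. List the distinct terms of the $w$-chain in order as $b_0=w'_0,\dots,b_k=w_n$, so that $k\geq n_0$. Define $S_k=T_n$ and
$$S_{j-1}=\{c(z,b_{j-1}): z\equiv_{C^*}y,\ z\notin\{b_{j-1},b_j\},\ c(z,b_j)\in S_j\}.$$
Then $c(y,b_j)\in S_j$ for all $j$. By Lemma 3.1, $c(y',b_j)\in S_j$ for some $j$, and hence for $j=0$.

The definition of the sets $S_j$ and homogeneity now give vertices $b'_0=b_0,b'_1,\dots,b'_k$ such that $c(y',b'_j)\in S_j$ and $(b'_{j-1},b'_j)$ is isomorphic to $(b_{j-1},b_j)$ over $C^*$. We may choose them outside the $u$-chain. They form a $w$-chain with $c(u'_n,b'_k)\in T_n$. So (1) yields $c(u'_0,w'_0)\in T_0$, a contradiction. ∎

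## 4. Folding colours

### 4.1. The procedure

Let $\mathcal C$ be a class of valid graphs with additional structure, in which some pairs are *variable*. Each variable pair has one of finitely many *kinds*. Assume that a valid recolouring of variable pairs preserves both membership in $\mathcal C$ and all kinds.

Give each kind $\kappa$ the *list* $\Lambda_\kappa=L$. A member of $\mathcal C$ is *reduced* if every variable pair has its colour in the list of its kind. Repeat the following step for as long as possible.

> Choose $\kappa$ and distinct $k,k'\in\Lambda_\kappa$ such that, in every reduced member, recolouring any single pair of kind $\kappa$ from $k$ to $k'$ preserves validity. Delete $k$ from $\Lambda_\kappa$ and record the substitution $k\mapsto k'$ for $\kappa$.

Let $r^t_\kappa\colon L\to L$ be the composition of the substitutions recorded for $\kappa$ in the first $t$ steps. Let $r_\kappa$ be the final map, and put $r^t_\kappa=r_\kappa$ once the procedure has stopped. A *$t$-mixture* applies to the colour of each variable pair either $r^t_\kappa$ or $r^{t+1}_\kappa$, with a free choice for each pair. Then:

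- **(F1)** $r^0_\kappa=\mathrm{id}$ and $r^t_\kappa r^{t'}_\kappa=r_\kappa^{\max(t,t')}$.
- **(F2)** Every $t$-mixture keeps members of $\mathcal C$ valid.
- **(F3)** For distinct $k,k'$ in the final list of $\kappa$, some reduced member has a pair of kind $\kappa$ and colour $k$ which cannot be recoloured with $k'$. We call this member a *blocker*.

Property (F1) holds because $r^t_\kappa$ is a retraction onto the list after $t$ steps, and later maps factor through it. Property (F2) follows by induction on $t$, recolouring one pair at a time. Property (F3) says that no further step is possible. From now on, "reduced" refers to the final lists.

### 4.2. Warm-up: merging twins

**Proposition 4.1.** *There are $s\geq1$ and maps $f_0,\dots,f_s\colon L^2\to L$ with the following properties.*

1. *All of them satisfy $f_j(k,k)=k$. Moreover, $f_0$ is the first projection, $f_s$ is the second projection, and one of the maps, denoted by $*$, is commutative.*
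2. *Let $Y$ be valid, let $c(x,x')=\tau$, and let $j<s$. Replace $x,x'$ by one vertex $y$ with*
$$c(y,w)=f_{j(w)}\big(c(x,w),c(x',w)\big),$$
*where $j(w)\in\{j,j+1\}$ is arbitrary. The result is valid.*

*Proof.* Consider valid graphs with three distinguished vertices $x,x',y$, pairwise joined by $\tau$. Call any other vertex $w$ *neutral* if $c(x,w)=c(x',w)$. Let $\mathcal C$ consist of those graphs in which $c(y,w)=c(x,w)$ for all neutral $w$. For non-neutral $w$, the pair $yw$ is variable, and its kind is the set $\{c(x,w),c(x',w)\}$. Run the procedure.

We claim that $r_\kappa(k)=r_\kappa(k')$ for $\kappa=\{k,k'\}$. If the list of $\kappa$ is a singleton, this is clear. Otherwise, by (F3), some reduced member has a pair $e$ of kind $\kappa$.

In any reduced member, let $C$ consist of $x,x'$ and the neutral vertices, and let $\mathcal E$ be the set of variable pairs. Condition (R) holds by (F2). Given a variable pair $yw$, take a blocker for each other colour in its list. Strongly amalgamate these blockers with the graph over $\{x,x',y,w\}$, exchanging $x$ and $x'$ in a blocker if necessary. The result is reduced. Its new non-neutral vertices pin $yw$, since by (F2) the retraction of a possible colour is possible.

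Repeating this for the new variable pairs, we reach a reduced member in which $e$ has depth at least $2n_0$. Both $k$ and $k'$ are possible for $e$ over $C$, as one sees by replacing $y$ with a twin of $x$ or of $x'$. Lemma 3.2 proves the claim.

Choose $t_0\geq1$ by which the procedure has stopped, and put $s=2t_0$. For $k\neq k'$ and $t\leq t_0$ define
$$f_t(k,k')=r^t_{\{k,k'\}}(k),\qquad f_{s-t}(k,k')=r^t_{\{k,k'\}}(k'),$$
and put $f_j(k,k)=k$. By the claim, $f_{t_0}$ is well defined and commutative. For (2), add a twin $y$ of $x$ (or of $x'$, if $j\geq t_0$), apply (F2), and delete $x$ and $x'$. ∎

### 4.3. Erasing distant pairs

Put $m=2^{2n_0+1}$, and let $D$ be valid. An *extension* of $D$ is a finite complete $L$-graph $X\supseteq D$, not necessarily valid, with a pseudometric $d$ on $X\setminus D$ taking values in $\{0,\dots,m\}$.

A pair $uv$ in $X\setminus D$ is variable if $d(u,v)\geq2$. Its kind consists of $d(u,v)$ and the isomorphism type of the $L$-graph $D\cup\{u,v\}$ with the edge $uv$ removed and the subset $D$ marked. Run the procedure for the class of valid extensions, once for each isomorphism type of $D$. We include the kinds which occur only in invalid extensions.

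Let $\Phi(X)$ be the result of applying the final maps $r_\kappa$ to all variable pairs of $X$.

**Proposition 4.2.**

1. *If $\kappa$ has distance $m$, then $r_\kappa$ is constant.*
2. *Let $X$ be an extension such that $D\cup Y$ is valid for every $Y\subseteq X\setminus D$ of diameter less than $m$. Then $\Phi(X)$ is valid.*

*Proof.* (1) Reduced extensions can be strongly amalgamated over $D\cup e$ for any pair $e$. Indeed, amalgamate the colourings in $\mathcal K$, extend the pseudometrics by shortest paths truncated at $m$, and apply $\Phi$.

Take $C=D$ and let $\mathcal E$ be the set of variable pairs, so that (R) holds in every reduced extension. We show by induction on $i$ that a pair $uw$ with $d(u,w)\geq2^{i+1}$ has depth at least $i$ in some larger reduced extension. For $i=0$ there is nothing to prove. For $i\geq1$, attach blockers for all other colours in the list of $uw$. The set $W$ of new vertices pins $uw$. For each $z\in W$, one of $d(u,z)$, $d(w,z)$ is at least $2^i$. Apply the induction hypothesis to these pairs in turn.

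Suppose that the list of $\kappa$ contains distinct colours $k,k'$. By (F3), each of them is the colour of a pair of kind $\kappa$ in a reduced extension. Hence both are possible over $D$ for such a pair. This pair can be given depth at least $2n_0$, so Lemma 3.2 gives $k=r_\kappa(k)=r_\kappa(k')=k'$, a contradiction.

(2) We use induction on $|X|$. If $X\setminus D$ has diameter less than $m$, apply (F2). Otherwise choose $u,v$ with $d(u,v)=m$. By induction, $\Phi(X)\setminus\{u\}$ and $\Phi(X)\setminus\{v\}$ are valid. By strong amalgamation, some valid $X'$ differs from $\Phi(X)$ at most in the colour of $uv$. Now $\Phi(X')$ is valid, and it equals $\Phi(X)$ by (F1) and (1). ∎

## 5. Completing locally chordal graphs: Proof of Theorem 1.2

Let $\Gamma$ be a finite $L$-graph whose cliques are valid and have at most $\omega$ vertices. We colour its pairs in stages.

Let $w=h_1\dots h_\ell$ be a word over $\{0,\dots,\omega\}$ and let $\sigma$ be a clique. Define $B_w(\sigma)$ as the set of vertices $u$ for which there are cliques $\sigma=\sigma_0,\sigma_1,\dots,\sigma_\ell$ with $u\in\sigma_\ell$ and
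$$\sigma_i=\sigma_{i-1}\quad\text{or}\quad|\sigma_{i-1}\cap\sigma_i|\geq h_i\qquad(1\leq i\leq\ell).\tag{2}$$
A *$w$-solution* is an $\mathrm{Aut}(\Gamma)$-invariant colouring of the pairs contained in some $B_w(\sigma)$ which extends the colouring of $\Gamma$ and makes every $B_w(\sigma)$ valid.

For the empty word, $\Gamma$ itself is a solution. For the one-letter word $0$, the set $B_0(\sigma)$ contains all vertices. Theorem 1.2 is therefore a special case of the following.

**Proposition 5.1.** *For every $h\in\{0,\dots,\omega\}$ and every word $w$ there is $N$, depending only on $h,w,\omega$ and $|L|$, such that if $\Gamma$ is $N$-chordal then every $w$-solution extends to an $hw$-solution.*

We use downward induction on $h$. For $h=\omega$ we have $B_{hw}=B_w$. So fix $h<\omega$ and a $w$-solution, and put
$$\ell=|w|,\qquad\lambda=2\ell+3,\qquad p=\lambda m+2\ell+4.$$
Write $B=B_w$. Write $B^+$ for the corresponding sets of the word obtained by prefixing $w$ with $p$ copies of the letter $h+1$.

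By $p$ applications of the induction hypothesis, we can choose $N\geq p$ so that the given solution extends to a solution for this longer word. Give all remaining pairs the colour $\tau$. We obtain an invariant colouring $c_0$ of all pairs, in which every $B^+(\sigma)$ is valid.

### Centres and rings

A *centre* is a clique with exactly $h$ vertices, and a *bag* is a clique with more than $h$ vertices. For a centre $x$ and a bag $\sigma$ put
$$D_x=B(x),\qquad R_x=\bigcup_{\text{cliques }\rho\supseteq x}B(\rho),\qquad\Omega(\sigma)=\bigcup_{\text{centres }x\subseteq\sigma}R_x.$$
We call $R_x$ the *ring* of $x$. For a bag $\sigma$ we have $B_{hw}(\sigma)=\Omega(\sigma)$. For any other clique, $B_{hw}(\sigma)$ either equals $B(\sigma)$ or lies in $\Omega(\sigma')$ for some bag $\sigma'$. So it suffices to make the sets $\Omega(\sigma)$ valid.

Let $\delta_x$ be the path distance in the graph $\Gamma-x$, possibly infinite.

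**Claim 5.2.** *Let $x,\rho$ be any cliques and let $u\in B(\rho)\setminus B(x)$. Then $\rho\not\subseteq x$, and $\delta_x(u,v)\leq\ell+1$ for all $v\in\rho\setminus x$. In particular, $B$ is monotone.*

*Proof.* Take $\rho=\sigma_0,\dots,\sigma_\ell\ni u$ as in (2). Note that $u\notin x$. Suppose that $\sigma_{i-1}\cap\sigma_i\subseteq x$ for some $i$, and take the largest such $i$. If $\sigma_i=\sigma_{i-1}$, then maximality forces $i=\ell$, so $u\in x$. Otherwise the sequence $x,\dots,x,\sigma_i,\dots,\sigma_\ell$ shows that $u\in B(x)$. Both are impossible.

Hence every $\sigma_{i-1}\cap\sigma_i$ has a vertex outside $x$. Both assertions follow. ∎

For a centre $x$, define a metric on $\Gamma\setminus D_x$ by
$$d_x=\min\big(m,\lceil\delta_x/\lambda\rceil\big).$$
We say that $x$ *acts* on $uv$ if $u,v\notin D_x$ and $d_x(u,v)\geq2$, that is, $\delta_x(u,v)>2\ell+3$.

Given a bag $\sigma$ and $u\in\Omega(\sigma)$, call $x$ the *home* of $u$ in $\sigma$ if $u\notin B(\sigma)$ and $x$ is the only centre in $\sigma$ with $u\in R_x$. A vertex has at most one home in $\sigma$.

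**Claim 5.3.**

1. *No centre acts on a pair contained in some $B(\rho)$. No centre other than $y$ acts on a pair contained in $R_y$.*
2. *If $u\in\Omega(\sigma)\setminus D_x$ and $x$ is not its home in $\sigma$, then $\delta_x(u,v)\leq\ell+1$ for some $v\in\sigma\setminus x$.*
3. *If $x$ acts on a pair in $\Omega(\sigma)$, then $x$ is the home of one of its vertices. In particular, $x\subseteq\sigma$.*

*Proof.* If $x\neq y$ are centres, there is $v\in y\setminus x$. By Claim 5.2, all of $R_y\setminus D_x$ is within $\delta_x$-distance $\ell+1$ of $v$. Similarly, $B(\rho)\setminus D_x$ is within distance $\ell+1$ of any vertex of $\rho\setminus x$. This gives (1).

In (2), the vertex $u$ lies in $B(\sigma)$ or in $R_y$ for a centre $y\subseteq\sigma$ other than $x$, so the same estimates apply. Two vertices as in (2) have distance at most $2\ell+3$, which gives (3). ∎

The next claim is our only use of chordality.

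**Claim 5.4.** *Let $x$ be a centre in a bag $\rho$, and let $u\in R_x\setminus D_x$. If $\delta_x(u,v)\leq\lambda m+\ell+1$ for some $v\in\rho\setminus x$, then $u\in B^+(\rho)$.*

*Proof.* Choose $\rho'\supseteq x$ with $u\in B(\rho')$, and choose $v'\in\rho'\setminus x$. By Claim 5.2, a shortest path $v=v_0,\dots,v_k=v'$ in $\Gamma-x$ has $k\leq p-2$. This path is induced, and each vertex of $x$ is adjacent to both its ends. That vertex is then adjacent to every $v_j$, since otherwise there would be an induced cycle of length between $4$ and $p$.

Consecutive cliques in the sequence
$$\rho,\quad x\cup\{v_0,v_1\},\quad\dots,\quad x\cup\{v_{k-1},v_k\},\quad\rho'$$
share at least $h+1$ vertices. Hence $B(\rho')\subseteq B^+(\rho)$. ∎

### Processing the centres

Fix a bag $\sigma$. A *blow-up* of $\Omega(\sigma)$ replaces each vertex outside $B(\sigma)$ by a non-empty finite set of copies. Copies inherit all distances and membership in all the sets defined above. They also inherit the colouring $c_0$, and two copies of one vertex receive the colour $\tau$.

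A colouring of a blow-up is *locally valid* if the following sets are valid:

- **(i)** the set $\Omega(\sigma)\cap B^+(\sigma)$;
- **(ii)** every set $D_x\cup Y$, where $x\subseteq\sigma$ is a centre and $Y\subseteq R_x\setminus D_x$ has $\delta_x$-diameter at most $\lambda m$.

The colouring $c_0$ is locally valid. Indeed, for non-empty $Y$ in (ii), choose $\rho\supseteq x$ such that $B(\rho)$ meets $Y$. Claims 5.2 and 5.4 give $D_x\cup Y\subseteq B^+(\rho)$. Adding twins preserves validity.

For each centre $x\subseteq\sigma$, a coloured blow-up together with $d_x$ is an extension of $D_x$ in the sense of Section 4.3. Its variable pairs are those on which $x$ acts. To *process* $x$ is to apply a $t$-mixture, for some $t$, to this extension. To process $x$ *fully* is to apply $\Phi$. By Claim 5.3(1), pairs within a set $B(\rho)$ are never recoloured.

**Lemma 5.5.** *Processing a centre preserves both validity and local validity. Fully processing all centres in $\sigma$, in any order, turns a locally valid colouring into a valid one.*

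*Proof.* By (F2), processing $x$ preserves the validity of every set containing $D_x$. It does not change the sets (ii) belonging to other centres, by Claim 5.3(1). This proves the first assertion.

Let $x_1,\dots,x_k$ be the order of processing. Let $Z_0$ be the set (i), and put $Z_j=Z_{j-1}\cup R_{x_j}$. We show that $Z_j$ is valid after $x=x_j$ has been processed. By Proposition 4.2(2), it suffices to check that, just before this step, $D_x\cup Y$ is valid for each $Y\subseteq Z_j\setminus D_x$ of $d_x$-diameter less than $m$.

If $Y\subseteq R_x$, this is a set of type (ii). Otherwise, by Claim 5.3(2), some vertex of $Y$ is within $\delta_x$-distance $\ell+1$ of $\sigma\setminus x$. Claim 5.4 then gives $Y\cap R_x\subseteq B^+(\sigma)$. So $D_x\cup Y\subseteq Z_{j-1}$, which is valid. ∎

### A sphere of colourings

It remains to remove the dependence on the order. Call a pair *plain* if it lies in some $B(\rho)$ or some $R_y$. Call the other pairs of the sets $\Omega(\sigma)$ *mixed*. The set $B(\sigma)$ lies in the ring of every centre in $\sigma$, so a mixed pair in $\Omega(\sigma)$ has both its vertices outside $B(\sigma)$.

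Let $q$ be the number of mixed pairs and put $n=q|L|+1$. Choose $T\geq1$ by which the folding procedures for all $D_x$ have stopped. Let $S$ be the boundary of the cube $[-T,T]^n$. The grid $\mathbb Z^n$ divides $S$ into *cells*. The grid $(\frac1s\mathbb Z)^n$, with $s$ from Proposition 4.1, divides it into *fine cells*.

Fix a linear order $<$ on the centres, a bag $\sigma$, and a cell with vertex set $F$. Blow up $\Omega(\sigma)$ by replacing each $u\notin B(\sigma)$ with copies $(u,\mathbf t,\varepsilon)$, where $\mathbf t\in F$ and $\varepsilon\in\{-,+\}$. Starting from $c_0$, perform $n$ *rounds*.

Round $i$ processes all centres in $\sigma$. It takes them in increasing order if $t_i\geq0$ for all $\mathbf t\in F$, and in decreasing order otherwise. A variable pair of current kind $\kappa$ is recoloured by

- $r_\kappa^{|t_i|}$, if it joins $(u,\mathbf t,\varepsilon)$ to a vertex of $B(\sigma)$;
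- $r_\kappa^{\min(|t_i|,|t'_i|)}$, if it joins $(u,\mathbf t,\varepsilon)$ to $(v,\mathbf t',\varepsilon')$.

The exponents in one round differ by at most one, so these are mixtures. Since the cell lies in $S$, some round processes all centres fully. By Lemma 5.5, the final colouring is valid. We now describe it.

*Plain pairs.* Let $e$ be plain. If no centre acts on $e$, its copies keep the colour $c_0(e)$. Otherwise exactly one centre $y$ acts on it, and $e\subseteq R_y$. The kind $\kappa$ of $e$ over $D_y$ is then determined by pairs lying in sets $B(\rho)$, so it never changes. By (F1), all copies of $e$ end with the colour $r_\kappa(c_0(e))$.

In both cases the final colour depends only on $e$. We denote it by $c_1(e)$. The colouring $c_1$ is invariant and extends the given $w$-solution.

*Mixed pairs.* For a mixed pair $uv$, let $I(uv)$ consist of the centres $x$ acting on $uv$, together with the centres acting on some pair $ua$ or $va$ with $a\in D_x$ for such an $x$. This definition does not mention a bag.

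**Claim 5.6.** *We have $|I(uv)|\leq2$. The final colour between $(u,\mathbf t,\varepsilon)$ and $(v,\mathbf t',\varepsilon')$ depends only on $u,v,\mathbf t,\mathbf t'$ and the restriction of $<$ to $I(uv)$.*

*Proof.* Let $\sigma$ be any bag with $u,v\in\Omega(\sigma)$. If $x$ acts on $uv$, then $x\subseteq\sigma$. So $D_x\subseteq B(\sigma)$, and no vertex of $D_x$ has a home in $\sigma$. By Claim 5.3(3), every member of $I(uv)$ is the home of $u$ or of $v$. Hence $|I(uv)|\leq2$, and all members of $I(uv)$ are processed, whichever bag we use.

The colour in question changes only when a centre $x$ acting on $uv$ is processed. The map applied then is determined by the exponent, by $d_x(u,v)$, and by the current colours from the two copies to $D_x$. These last are colours of copies of plain pairs. Each of them changes only when its acting centre, a member of $I(uv)$, is processed, and then by a map determined by the exponent.

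Finally, the direction of round $i$ is determined by $t_i,t'_i$ unless both are zero. In that case the round changes none of these colours. ∎

Denote this colour by $\gamma^<(u,\mathbf t;v,\mathbf t')$. We next merge the copies of each vertex.

Let $\mathbf z$ be a point of the fine grid in the cell with vertex set $F$. Define $f_{\mathbf z}\colon L^F\to L$ by going, in increasing order, through the coordinates $i$ in which the cell is not constant. Let $a$ and $a+1$ be the two values of $|t_i|$ on $F$, and write $|z_i|=a+j/s$. Merge every two entries whose indices differ only in coordinate $i$ using $f_j$, taking the entry with $|t_i|=a$ as the first argument.

For a mixed pair $uv$ put
$$\alpha^<_{\mathbf z}(u,v)=f_{\mathbf z}\Big(\mathbf t'\mapsto f_{\mathbf z}\big(\mathbf t\mapsto\gamma^<(u,\mathbf t;v,\mathbf t')\big)\Big),\qquad
\varphi^<_{\mathbf z}(uv)=\alpha^<_{\mathbf z}(u,v)*\alpha^<_{\mathbf z}(v,u).$$
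Since $f_0$ and $f_s$ are the projections, these values do not depend on the cell containing $\mathbf z$. Since $*$ is commutative, $\varphi^<_{\mathbf z}$ is a function of the unordered pair.

Let $>$ be the reverse of $<$. For $g\in\mathrm{Aut}(\Gamma)$, let $g{<}$ be the image of $<$ under $g$. Directly from the construction,
$$\varphi^{g<}_{\mathbf z}(ge)=\varphi^<_{\mathbf z}(e),\qquad\varphi^<_{-\mathbf z}(e)=\varphi^>_{\mathbf z}(e).\tag{3}$$

### Proofs

**Lemma 5.7.** *Fix an order $<$ and a fine cell. For each mixed pair $e$, choose any vertex $\mathbf z(e)$ of this fine cell. Colour plain pairs by $c_1$ and each mixed pair $e$ by $\varphi^<_{\mathbf z(e)}(e)$. Then every $\Omega(\sigma)$ is valid.*

*Proof.* Take a cell containing the fine cell, and the valid blow-up constructed for it. For $u\in\Omega(\sigma)\setminus B(\sigma)$ and a sign $\varepsilon$, we merge the $\tau$-coloured clique $\{(u,\mathbf t,\varepsilon):\mathbf t\in F\}$ into one vertex $u^\varepsilon$. We do this two vertices at a time, following the definition of $f_{\mathbf z}$.

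Towards a vertex derived from $v$, where $uv$ is mixed, use the map $f_j$ prescribed by $\mathbf z(uv)$. The indices $j$ used in one merging differ by at most one, because all $\mathbf z(e)$ lie in one fine cell. Towards any other vertex, the two merged vertices have the same colour, and this colour is kept. In particular, all vertices derived from $u$ stay joined by $\tau$. By Proposition 4.1, each merging preserves validity.

Enumerate $\Omega(\sigma)\setminus B(\sigma)$ as $u_1,\dots,u_k$, and create the merged vertices in the order
$$u_1^-,\dots,u_k^-,\ u_k^+,\dots,u_1^+.$$
Let $e=u_iu_j$ be mixed with $i<j$. Then $u_i^-$ is created before both $u_j^-$ and $u_j^+$, so it has the colour $\alpha^<_{\mathbf z(e)}(u_i,u_j)$ to both. The vertex $u_i^+$ is created after them, so it has the colour $\alpha^<_{\mathbf z(e)}(u_j,u_i)$ to both.

Finally, merge $u_i^-$ and $u_i^+$ using $*$, for $i=1,\dots,k$ in this order. The result is valid, and it is the colouring in the statement. ∎

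*Proof of Proposition 5.1.* Identify the colours with the standard basis vectors of $\mathbb R^L$. Extend $\mathbf z\mapsto\varphi^<_{\mathbf z}(e)$ multilinearly over each fine cell, obtaining a continuous map $\mathbf z\mapsto\mu^<_{\mathbf z}(e)$ on $S$. Its values are probability vectors, and it still satisfies (3).

Fix an order $<$, and define $\psi\colon S\to\mathbb R^{q|L|}=\mathbb R^{n-1}$ by
$$\psi(\mathbf z)=\big(\mu^<_{\mathbf z}(e)-\mu^>_{\mathbf z}(e)\big)_{e\text{ mixed}}.$$
By (3), $\psi(-\mathbf z)=-\psi(\mathbf z)$. The Borsuk–Ulam theorem says that a continuous odd map from the $(n-1)$-sphere to $\mathbb R^{n-1}$ has a zero (see [Mat03]). Let $\mathbf z$ be a zero of $\psi$.

By Claim 5.6, $\mu^<_{\mathbf z}(e)$ depends only on the restriction of $<$ to $I(e)$. This set has at most two elements, so every order agrees on it with $<$ or with $>$. Hence $\mu(e)=\mu^<_{\mathbf z}(e)$ is the same for all orders. By (3), $\mu(ge)=\mu(e)$ for every $g\in\mathrm{Aut}(\Gamma)$.

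Fix an enumeration of $L$. Give each mixed pair $e$ the first colour in the support of $\mu(e)$, and colour plain pairs by $c_1$. This colouring is invariant and extends the $w$-solution.

Choose a fine cell containing $\mathbf z$. The colour of each mixed pair $e$ equals $\varphi^<_{\mathbf z(e)}(e)$ for some vertex $\mathbf z(e)$ of that fine cell. By Lemma 5.7, every $\Omega(\sigma)$ is valid, so we have an $hw$-solution. ∎

This proves Theorem 1.2.

## 6. Applications

### 6.1. EPPA-witnesses

*Proof of Theorem 1.1.* Let $A\in\mathcal K$ be non-empty. Choose $N\geq|A|+2$ large enough for Theorem 1.2 with $\omega=|A|$, and let $\Gamma$ be given by Theorem 2.2.

By Theorem 2.2(3), $\Gamma$ has no clique with $|A|+1$ vertices. So every clique lies in a copy of $A$ and belongs to $\mathcal K$. Theorem 1.2 gives a completion of $\Gamma$ in $\mathcal K$ which retains all its automorphisms. As $A$ is complete, it is a substructure of this completion, which is therefore an EPPA-witness for $A$. ∎

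### 6.2. Automorphism groups

**Proposition 6.1.** *Let $B_1,B_2\in\mathcal K$ intersect in a common substructure $A$. They have a strong amalgam in $\mathcal K$ with the following property: whenever $g_1\in\mathrm{Aut}(B_1)$ and $g_2\in\mathrm{Aut}(B_2)$ preserve $A$ and agree on it, $g_1\cup g_2$ is an automorphism of the amalgam.*

*Proof.* Take any strong amalgam on $B_1\cup B_2$. Regard it as an extension of $A$, with distance $0$ inside each $B_i\setminus A$ and distance $m$ between them. Apply $\Phi$. This leaves $B_1$ and $B_2$ unchanged. By Proposition 4.2(1), the colour of any other pair now depends only on its kind, and $g_1\cup g_2$ preserves kinds. ∎

*Proof of Corollary 1.3.* We use the results of Kechris and Rosendal [KR07]; see also [HKN22, Section 2.5]. EPPA implies that $G$ has an increasing chain of compact subgroups with dense union, so $G$ is amenable.

For each $n$, consider the class of members of $\mathcal K$ equipped with $n$ partial automorphisms. By EPPA, every such system extends to one whose maps are total. By Proposition 6.1, systems with total maps amalgamate, including over the empty set. Thus the class has the joint embedding and weak amalgamation properties, which is the criterion for ample generics in [KR07]. The small index property and automatic continuity are consequences of ample generics proved there. ∎

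### 6.3. Checking the hypothesis

Suppose that $M$ has no algebraicity and has weak elimination of imaginaries. Then every open subgroup $H\leq G$ lies between the pointwise and the setwise stabiliser of some finite set $X$. If $G_{C\cup\{a\}}\leq H\leq G_C$, the absence of algebraicity gives $C\subseteq X\subseteq C\cup\{a\}$. So $H$ is $G_C$ or $G_{C\cup\{a\}}$, and the age of $M$ is hereditarily primitive.

For a concrete class the condition is often immediate. For metric spaces with distances in $\{1,\dots,\delta\}$, each orbit over a finite set is the Fraïssé limit of such a class for some $\delta'\leq\delta$. An invariant equivalence relation containing a distance $j$ contains the distance $1$, because of the triangle $(j,j,1)$, and is therefore universal. Theorem 1.1 thus contains the theorem of Solecki and Vershik for rational distances.

## 7. Conclusion

Our argument does not cover classes with definable equivalence relations. There the colours of many pairs may be tied together, and Lemma 3.1 fails.

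**Question 7.1.** Does every amalgamation class of finite complete $L$-graphs, with $L$ finite, have EPPA?

We have not proved coherent EPPA in the sense of [SS19]. Since Theorem 1.2 preserves all automorphisms, any coherent choice of $\Gamma$ in Theorem 2.2 yields a coherent witness.

The Borsuk–Ulam theorem was needed because we do not know whether the operators belonging to different centres can be chosen to commute. This suggests a structural question.

**Question 7.2.** Does the Fraïssé limit of every class in Theorem 1.1 have a stationary independence relation?
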